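\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{applem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\@addtoreset{thm}{section}
\makeatother

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\syz}{syz}
\newcommand{\SI}{\mathrm{SI}}
\newcommand{\TExt}{\widehat{\mathrm{Ext}}{}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
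\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\op}{\mathrm{op}}

\title{Quiver GIT for Threefold Flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct every terminal threefold flip as a moduli space of objects in the derived category of the space being flipped. The canonical covering stack of a flipping contraction $X\to\Spec R$ carries a tilting bundle $T$ built from powers of the anticanonical bundle. We prove that $X$ and its flip $X^+$ are the main components of two quiver GIT quotients of the single algebra $\End(T)^{\op}$. If $R$ is complete local and $X$ has no point of type $cAx/4$ then they are the entire reduced quotients.

The existence of $X^+$ is not assumed. We show that pluricanonical sections, or their squares, are determinants of maps between summands of copies of $T$, so Mori's flip theorem follows from Hilbert's theorem on rings of invariants. This carries out, in a modified form, a proposal of Bridgeland. The same results hold for all small contractions of terminal threefolds with nef anticanonical class.
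\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
A threefold flop can be built from the derived category of the variety being flopped. Bridgeland \cite{Br} constructed the flop of a smooth threefold as a moduli space of perverse point sheaves, and Chen \cite{Ch} allowed Gorenstein terminal singularities. Van den Bergh \cite{VdB} identified perverse sheaves with modules over the endomorphism algebra of a tilting bundle, and Karmazyn \cite{Kar} showed that both sides of such a flop are quiver GIT quotients of these algebras. This is a basic input to the homological minimal model program of Wemyss \cite{We}.

For flips the corresponding problem has remained open. In the introduction to \cite{Br}, Bridgeland suggested that flips should also be moduli spaces of perverse sheaves, and that this would give a simpler proof of Mori's theorem \cite{Mo88} that they exist. Abramovich and Chen \cite{AC} studied the Francia flips, working as in Kawamata \cite{Kaw} on the canonical covering stack. They found that the usual moduli space of perverse point sheaves is not the flip, and that after a change of perversity the flip is its main component. Their proof is specific to these examples and uses the existence of the flip. Karmazyn's theorem realises each side of any flip as a quiver GIT quotient, but for two different algebras, the second of which is defined using the flip. The familiar description of flips by variation of $\mathbb{G}_m$-quotients \cite{Th} also starts from finite generation of the canonical algebra.

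In this paper we construct all terminal threefold flips by quiver GIT, from one algebra defined before the flip.

\subsection{Sections as Semi-invariants}
Let $X\to\Spec R$ be a small contraction of a terminal threefold with $-K_X$ relatively nef. Let $\cX$ be the canonical covering stack of $X$ and $\omega$ its canonical line bundle. We show that $\cO,\omega^{-1},\omega^{-2},\dots$ determine a tilting bundle $T$ on $\cX$. Put $A=\End(T)^{\op}$ and take the dimension vector given by the ranks of the summands of $T$. We write $\SI_\theta$ for the semi-invariants of weight $\theta$ and $\cM_\theta$ for the quiver GIT quotient. \emph{Throughout, representation schemes and their quotients carry the reduced structure.} The \emph{main component} of $\cM_\theta$ is the one which is birational to $\Spec R$.

\begin{thm*}[Theorems \ref{FG} and \ref{Component}]
For every line bundle $L$ on $\cX$ the algebra $R(L)=\bigoplus_{k\ge0}H^0(L^k)$ is finite over a quotient of a finitely generated ring of quiver semi-invariants, after completing $R$ at any point with one-dimensional fibre. In particular $R(L)$ is finitely generated. Moreover $\Proj R(L)$ is the main component of $\cM_\theta$ for an explicit $\theta$.
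\end{thm*}

One family in the classification of terminal singularities, $cAx/4$, behaves differently from the others. In its absence we determine all the relevant semi-invariants.

\begin{thm*}[Theorem \ref{Whole}]
Suppose that $R$ is complete local and that $X$ has no point of type $cAx/4$. Then the $A$-module $\Hom(T,L)$ has projective dimension at most one for every line bundle $L$. Its class defines a weight $\theta_L$, and
\[
\SI_{\theta_L}\cong H^0(L).
\]
After replacing $L$ by a power, $\cM_{\theta_L}\cong\Proj R(L)$.
\end{thm*}

The mechanism is as follows. Let $N\subset L$ be the subsheaf generated by the maps $T\to L$. Serre duality and the nefness of $-K_X$ show that a first syzygy of $N$ is Cohen--Macaulay and has no self-extensions. A local argument then shows that it is locally free away from the $cAx/4$ points. This gives a Hilbert--Burch resolution of $N$, which exhibits each section of $L$ as a determinant.

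Several steps adapt known ideas. The construction of $T$ by universal extensions follows Van den Bergh \cite{VdB} and Hille and Perling \cite{HP}; for tilting bundles on schemes with one-dimensional fibres see also Tomonaga \cite{To}. That the negativity of $K_X$ should enter through the one-sided exactness of $-\otimes\omega$ is an observation of \cite{AC}. The rigidity of $N$ is modelled on the theory of reflexive tilting modules over Calabi--Yau algebras \cite{IR,IW}. The local argument is an equivariant form of Dao's use of Hochster's theta invariant \cite{Dao1,Dao2}.

\subsection{Applications to the Minimal Model Program}
Taking $L$ to be a negative and then a positive power of $\omega$ gives our main application.

\begin{cor*}[Corollary \ref{Flips}]
Let $X\to\Spec R$ be a flipping contraction of a terminal threefold. Then the flip $X^+$ exists, and there are stability conditions $\theta^{\pm}$ such that
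\[
X\longrightarrow\Spec R\longleftarrow X^+
\qquad\text{is obtained from}\qquad
\cM_{\theta^-}\longrightarrow\cM_0\longleftarrow\cM_{\theta^+}
\]
by taking main components. If $R$ is complete local and $X$ has no point of type $cAx/4$, then $\theta^\pm$ can be chosen so that the two diagrams are isomorphic.
\end{cor*}

The existence statement is Mori's theorem; what is new is the moduli description and the proof. From birational geometry the proof of this corollary needs only Kawamata--Viehweg vanishing and the local classification of terminal singularities. It does not use the classification of extremal neighbourhoods, or reduce flips to flops.

The quotients are not fine moduli spaces in general. An example in Section \ref{Example} shows that this cannot be avoided, and also that Van den Bergh's algebra on the variety $X$ does not suffice. When $X$ has a point of type $cAx/4$ we do not know whether $\theta^+$ can be chosen with $\cM_{\theta^+}$ irreducible.

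\subsection{Outline}
Section \ref{Prelim} fixes the setting and states the results we quote. In Section \ref{Lemmas} we construct $T$ and write sections as determinants. Section \ref{Results} contains the main theorems, and Section \ref{Applications} applies them to flips and other small modifications. The local calculation at points of type $cAx/4$ is in Appendix \ref{App}.

\section{Preliminaries}\label{Prelim}

\subsection{Geometric and Notational Preliminaries}
We work over $\CC$, in the following setting.

\begin{ass}\label{Setting}
In the \emph{algebraic case}, $f:X\to\Spec R$ is a projective birational morphism of normal threefolds which contracts no divisor, $X$ is terminal, and $-K_X$ is $f$-nef. In the \emph{complete case}, $f$ is the base change of such a morphism to the completion at a closed point with one-dimensional fibre.
\end{ass}

The canonical covering stack is
\[
\pi:\cX=\Big[\Spec_X\Big(\bigoplus_{j\in\ZZ}\cO_X(jK_X)\Big)\Big/\mathbb{G}_m\Big]\longrightarrow X,
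\]
see \cite{Kaw,AC}. Near a point of index $m$ it is the quotient of the index one cover by $\mu_m$. It is normal and Gorenstein, and only finitely many of its points are singular or have a non-trivial stabiliser. Its canonical line bundle $\omega$ generates the character group of every stabiliser. The functor $\pi_*$ is exact and $\pi_*\omega^j=\cO_X(jK_X)$. Sheaves are coherent, and cohomology is taken on $\cX$ unless indicated otherwise.

Let $U\subset\Spec R$ be the largest open set over which $\cX\to\Spec R$ is an isomorphism. Its complement is finite, and in the complete case it is the closed point $\mathfrak{m}$. We also view $U$ as an open subset of $\cX$. Its complement $C\subset\cX$ is proper over $\CC$ and has dimension at most one, so sections of vector bundles extend uniquely from $U$ to $\cX$.

\begin{lem}\label{Basic}\hfil
\begin{itemize}
\item[i)] For any sheaf $F$ the $R$-modules $H^i(F)$ are finitely generated, and vanish for $i\ge2$. Hence $\Ext^1(E,-)$ is right exact for any vector bundle $E$, and $\Ext^1(F,F')\to H^0(\mathcal{E}xt^1(F,F'))$ is surjective for all $F,F'$.
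\item[ii)] $H^1(P\otimes\omega)=0=H^1(P)$ for any relatively nef line bundle $P$ in the algebraic case, and for its pullback in the complete case.
\item[iii)] If $F$ is supported on $C$ and $E$ is a vector bundle, then
\[
\Ext^i(F,E)\cong H^{3-i}(F\otimes E^\vee\otimes\omega)^*.
\]
\item[iv)] There is an $r>0$ such that $-rK_X$ is Cartier and globally generated.
\end{itemize}
\end{lem}
\begin{proof}
Part i) holds since $\pi_*$ is exact and $f$ is projective with fibres of dimension at most one. By flat base change the other parts reduce to the algebraic case. There ii) is Kawamata--Viehweg vanishing \cite[Theorem 1-2-5, Remark 1-2-6]{KMM}, applied to the nef bundles $P$ and $P\otimes\omega^{-1}$, and iv) is the base point free theorem \cite[Theorem 3-1-1]{KMM}. Bigness is automatic because $f$ is birational. For iii) put $F'=F\otimes E^\vee\otimes\omega$. Duality for the finite index one covers gives $\Ext^i(F',\omega)\cong\Ext^i_X(\pi_*F',\omega_X)$. Now apply Serre duality on the Cohen--Macaulay variety $X$ to the properly supported sheaf $\pi_*F'$.
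\end{proof}

\subsection{Terminal Singularities}\label{Terminal}
Let $p\in X$ be a closed point of index $m$, and let $S$ be the completed local ring of its index one cover. The action of $\mu_m$ is a $\ZZ/m$-grading of $S$. A sheaf on $\cX$ has a completed stalk at $p$ which is a graded $S$-module, and $\pi_*$ takes the part of degree zero. We write $M(j)_i=M_{i+j}$. We need the following consequence of the classification of terminal singularities.

\begin{thm}[{\cite{Mo85}, \cite[Section 6]{Reid}}]\label{Classification}
Either $S$ is regular, or $S=\CC[[x,y,z,t]]/(w)$ is an isolated singularity, with $x,y,z,t,w$ homogeneous and $w(0,0,0,t)\neq0$, and one of the following holds.
\begin{itemize}
\item[a)] The degrees of $x,y,z$ are prime to $m$, and $t$ and $w$ have degree $0$.
\item[b)] $m=4$, the degrees of $x,y,z,t,w$ are $1,3,1,2,2$, and $w=x^2+y^2+g(z,t)$.
\end{itemize}
\end{thm}

In case b) the point $p$ is said to have type $cAx/4$.

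\subsection{Derived Categories and Tilting}
A vector bundle $T$ on $\cX$ is \emph{tilting} if $\Ext^i(T,T)=0$ for $i>0$ and $T$ generates, meaning that $\mathbb{R}\Hom(T,F)=0$ implies $F=0$ for complexes of quasicoherent sheaves. Then $\mathbb{R}\Hom(T,-)$ is an equivalence from the derived category of $\cX$ to that of the finite $R$-algebra $A=\End(T)^{\op}$.

We write $\add T$ for the category of summands of the bundles $T^{\oplus a}$. An \emph{approximation} of a sheaf $F$ is a map $T^{\oplus a}\to F$ whose components generate the $R$-module $\Hom(T,F)$. If an approximation is surjective then its kernel $F'$ satisfies $\Ext^1(T,F')=0$.

\subsection{Quivers and Quiver GIT}\label{GIT}
Fix a decomposition $T=\bigoplus_{i=0}^nE_i$ into non-zero bundles with $E_0=\cO$, and put $d_i=\rk E_i$. A \emph{standard} bundle is a direct sum $F=\bigoplus E_i^{\oplus a_i}$, and we write $[F]=(a_i)\in\ZZ^{n+1}$. Replacing $T$ by another bundle with the same $\add T$ changes $A$ by a Morita equivalence. In the complete case the Krull--Schmidt theorem holds, and we always take the $E_i$ to be the distinct indecomposable objects of $\add T$. Then every object of $\add T$ is standard. In the algebraic case we can make finitely many given objects of $\add T$ standard by adjoining them to $T$.

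Let $Q$ be the quiver with vertices $0,\dots,n$ whose arrows $j\to i$ are a finite set of $R$-module generators of $\Hom(E_i,E_j)$, so that $A$ is a quotient of $R\otimes_\CC\CC Q$. A representation of $A$ of dimension $d$ over a commutative $R$-algebra $k$ is an $R$-linear contravariant functor $M$ from standard bundles to $k$-modules with $M(E_i)=k^{d_i}$. These are parametrised by a closed subscheme of $\Spec R\times\Rep_d(Q)$. Let $\Spec B$ be its reduction, on which $G=\prod\mathrm{GL}_{d_i}$ acts by change of basis.

For $\theta\in\ZZ^{n+1}$ let $\SI_\theta\subset B$ be the semi-invariants for the character $\prod\det(g_i)^{\theta_i}$. For a stability condition, that is a $\theta$ with $\sum\theta_id_i=0$, the quiver GIT quotient is
\[
\cM_\theta=\Proj\bigoplus_{k\ge0}\SI_{k\theta}.
\]
By King \cite{King}, its closed points are the S-equivalence classes of $\theta$-semistable $A$-modules of dimension $d$ on which $R$ acts by scalars.

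A map $\varphi:F_1\to F_0$ between standard bundles of equal rank defines a semi-invariant
\[
\sigma_\varphi(M)=\det M(\varphi)
\]
of weight $[F_1]-[F_0]$. These span all semi-invariants.

\begin{thm}[\cite{SV,DZ}]\label{FFT}
The $R$-module $\SI_\theta$ is spanned by the $\sigma_\varphi$ with $[F_1]-[F_0]=\theta$.
\end{thm}

The references prove that the semi-invariants in $\CC[\Rep_d(Q)]$ are spanned by determinants of matrices of linear combinations of paths, for any finite quiver. The form above follows because $B$ is an equivariant quotient of $R\otimes\CC[\Rep_d(Q)]$ and $G$ is linearly reductive.

The functor $F\mapsto F^\vee$ is a family of representations parametrised by $\cX$. Evaluating semi-invariants on it gives $R$-linear maps
\[
\rho:\SI_\theta\to H^0(D_\theta),\qquad D_\theta:=\bigotimes_i(\det E_i)^{-\theta_i},
\]
which respect products and satisfy $\rho(\sigma_\varphi)=\det\varphi$. Over $U$ the algebra $A$ is locally a matrix algebra, so every family of representations of dimension $d$ is locally isomorphic to $T^\vee$. Hence $\cM_\theta\to\Spec R$ is an isomorphism over $U$. The closure of $U$ is the main component.

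\section{Preliminary Lemmas}\label{Lemmas}
Everything in this section holds in both cases of Assumption \ref{Setting}.

\subsection{The Anticanonical Tilting Bundle}
Let $\cG$ be the smallest class of sheaves on $\cX$ which contains $\omega^{-j}$ for all $j\ge0$ and is closed under extensions and quotients. From this definition and Lemma \ref{Basic} i), ii),
\begin{equation}\label{Gprops}
F\in\cG\quad\Longrightarrow\quad F\otimes\omega^{-1}\in\cG\ \text{ and }\ H^1(F\otimes\omega)=0=H^1(F).
\end{equation}

\begin{prop}\label{Tilting}
There is a tilting bundle $T$ on $\cX$ with the following properties.
\begin{itemize}
\item[i)] A sheaf $F$ lies in $\cG$ if and only if $\Ext^1(T,F)=0$, and if and only if it is a quotient of some $T^{\oplus a}$.
\item[ii)] A vector bundle $E\in\cG$ with $\Ext^1(E,T)=0$ lies in $\add T$. In particular $\cO$ and $\omega^{-1}$ lie in $\add T$.
\end{itemize}
\end{prop}
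\begin{proof}
Take $r$ as in Lemma \ref{Basic} iv). Let $\mathcal{H}$ be the pullback of a very ample line bundle on $X$, chosen before any completion, such that $\mathcal{H}\otimes\omega^r$ is relatively nef. Put
\[
P_j=\omega^{-j},\qquad P_{r+j}=\mathcal{H}\otimes\omega^{-j}\qquad(0\le j<r).
\]
These line bundles lie in $\cG$. They also generate. Indeed $\cO_X\oplus\pi_*\mathcal{H}$ generates on $X$ by \cite[Lemma 3.2.2]{VdB}, so a complex $F$ orthogonal to all the $P_i$ has $\pi_*(F\otimes\omega^j)=0$ for $0\le j<r$, and hence is zero.

For $i\le k$ the bundle $P_k\otimes P_i^{-1}$ is relatively nef, so $\Ext^1(P_i,P_k)=0$. Fix $i$ and start with $E=P_i$. For $k=i-1,\dots,0$ in turn, replace $E$ by the extension
\[
0\to P_k^{\oplus a}\to E'\to E\to0
\]
defined by generators of the $R$-module $\Ext^1(E,P_k)$. This step kills $\Ext^1(-,P_k)$ and preserves the vanishing of $\Ext^1(-,P_l)$ for $l>k$. Call the resulting bundle $T_i$, and put $T=\bigoplus T_i$. Then $T$ is an iterated extension of the $P_k$ and $\Ext^1(T,P_k)=0$ for all $k$. So $T\in\cG$ and $\Ext^1(T,T)=0$. By induction each $P_i$ lies in the triangulated category generated by $T_0,\dots,T_i$. Thus $T$ is tilting.

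The sheaves with $\Ext^1(T,F)=0$ are closed under extensions and quotients. They include every $\omega^{-j}$ with $j\ge0$, since this is a quotient of a sum of copies of some $P_k$. So they include $\cG$. Next suppose that $\Ext^1(T,F)=0$, and let $F'$ be the image of an approximation. Then $\Hom(T,F')=\Hom(T,F)$ and $\Ext^1(T,F')=0$, so $\mathbb{R}\Hom(T,F/F')=0$ and $F=F'$. Finally, quotients of $T^{\oplus a}$ lie in $\cG$. This proves i).

For ii), an approximation $T^{\oplus a}\to E$ is surjective and its kernel $F$ lies in $\cG$. As $F$ is a quotient of some $T^{\oplus b}$ we get $\Ext^1(E,F)=0$, so the approximation splits. The last claim follows from \eqref{Gprops} with $F=T$.
\end{proof}

We fix such a $T$. By ii), $\add T$ consists of the bundles $E\in\cG$ with $\Ext^1(E,\cG)=0$, so it depends on no choices.

\begin{rem}
Finitely generated $A$-modules correspond to the complexes $E$ with cohomology in degrees $-1$ and $0$ such that $\mathcal{H}^0(E)\in\cG$ and $\Hom(\cG,\mathcal{H}^{-1}(E))=0$. When $\omega$ is trivial, $\cG$ consists of the globally generated sheaves and these complexes are the perverse sheaves of \cite{Br}.
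\end{rem}

\subsection{The Trace of the Tilting Bundle in a Line Bundle}
Let $L$ be a line bundle on $\cX$. Choose an approximation $T^{\oplus a}\to L$, and denote its kernel, image and cokernel by $\Omega$, $N$ and $Z$:
\begin{equation}\label{Sequences}
0\to\Omega\to T^{\oplus a}\to N\to0,\qquad 0\to N\to L\to Z\to0.
\end{equation}
Then $\Omega$ and $N$ lie in $\cG$, and $\Hom(T,N)=\Hom(T,L)$. In particular $H^0(N)=H^0(L)$.

\begin{lem}\label{Rigid}\hfil
\begin{itemize}
\item[i)] $Z$ is supported on $C$, and $\Hom(F,Z)=0$ for all $F\in\cG$.
\item[ii)] $\Ext^1(N,N)=0$.
\item[iii)] $\Ext^2(N,E)=0$ for every vector bundle $E$ with $E\otimes\omega^{-1}\in\cG$.
\item[iv)] $\Ext^1(\Omega,\Omega)=0$, and $\Ext^1(\Omega,E)=0$ for every vector bundle $E\in\cG$.
\item[v)] $\Omega$ is maximal Cohen--Macaulay.
\end{itemize}
\end{lem}
\begin{proof}
i) Since $U$ is open in $\Spec R$, the bundle $T^\vee\otimes L$ is generated over $U$ by its global sections. So $Z|_U=0$. From $\Hom(T,N)=\Hom(T,L)$ and $\Ext^1(T,N)=0$ we get $\Hom(T,Z)=0$, and the claim follows from Proposition \ref{Tilting} i).

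ii) As $\Hom(N,Z)=0$ and $\Ext^1(L,L)=H^1(\cO)=0$, there are injections
\[
\Ext^1(N,N)\hookrightarrow\Ext^1(N,L)\hookrightarrow\Ext^2(Z,L)\cong H^1(Z\otimes L^{-1}\otimes\omega)^*.
\]
The sheaf $Z\otimes L^{-1}$ is a quotient of $\cO$, so the last group vanishes by \eqref{Gprops}.

iii) As $\Ext^2(L,E)=0$, there is an injection
\[
\Ext^2(N,E)\hookrightarrow\Ext^3(Z,E)\cong\Hom(E\otimes\omega^{-1},Z)^*,
\]
and the last group vanishes by i).

iv) For $F\in\cG$ the group $\Ext^1(\Omega,F)$ injects into $\Ext^2(N,F)$. If $F$ is a vector bundle, this vanishes by iii) and \eqref{Gprops}. If $F=\Omega$, it lies between $\Ext^1(N,N)$ and $\Ext^2(N,T^{\oplus a})$, which vanish by ii) and iii).

v) A sheaf with zero-dimensional support lies in $\cG$ by Proposition \ref{Tilting} i). So $Z$ has no such subsheaf other than $0$. By \eqref{Sequences} and the depth lemma, at each closed point $N$ has depth at least $2$ and $\Omega$ has depth $3$.
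\end{proof}

\subsection{Rigid Modules over Terminal Singularities}\label{Local}
Let $p$ and $S$ be as in Section \ref{Terminal}.

\begin{prop}\label{LocalProp}
Let $M$ be a graded maximal Cohen--Macaulay $S$-module with $\Ext^1_S(M,M)_0=0$. Suppose that there is an exact sequence of ungraded modules
\[
0\to M\to S^{\oplus b}\to S\to W\to0\qquad\text{with }\dim W\le1.
\]
\begin{itemize}
\item[i)] If $p$ is not of type $cAx/4$ then $M$ is free.
\item[ii)] If $p$ is of type $cAx/4$ then there is a graded extension $0\to M\otimes\omega_S^{-1}\to M'\to M\to0$ with $M'$ free.
\end{itemize}
\end{prop}

If $S$ is regular there is nothing to prove, so assume it is not. Up to free summands, $M$ is the cokernel of $\phi$ for a graded matrix factorisation $\phi\psi=\psi\phi=w$ whose entries are non-units \cite[Chapter 7]{Yo}. Over $S$ these matrices form a two-periodic exact complex of free modules. Applying $\Hom_S(-,P)$ and taking cohomology gives the Tate cohomology $\TExt^i(M,P)$ of a finitely generated module $P$, see \cite{Bu}. Here $\TExt^1=\Ext^1$, and $\TExt^0$ is $\Hom$ modulo maps which factor through a free module. These groups have finite length since the singularity is isolated. The \emph{Herbrand difference}
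\[
h(P)=\dim\TExt^0(M,P)-\dim\TExt^1(M,P)
\]
is additive on short exact sequences and vanishes on free modules. The next lemma is due to Dao \cite{Dao1}; we include a direct proof.

\begin{lem}\label{Herbrand}
$h(P)=0$ if $\dim P\le1$. Consequently $h(M)=0$.
\end{lem}
\begin{proof}
Let $\ell$ be the size of $\phi$ and $e$ the rank of its cokernel, so that $\det\phi$ is a unit times $w^e$. Both Tate groups of the residue field have dimension $\ell$, so $h$ vanishes on modules of finite length. It therefore suffices to treat the normalisation $P\cong\CC[[s]]$ of a one-dimensional quotient domain of $S$.

The module $M$ is locally free away from the closed point. So over $\CC((s))$ the periodic complex is exact, and $\phi$ and $\psi$ have ranks $\ell-e$ and $e$. The two Tate groups of $P$ are then the torsion submodules of the cokernels of the transposes of $\phi$ and $\psi$ over $P$. Their lengths are the orders of the ideals generated by the $(\ell-e)$-minors of $\phi$ and the $e$-minors of $\psi$. By Jacobi's identity for $\psi=w\phi^{-1}$, each $e$-minor of $\psi$ is $\pm w^e/\det\phi$ times the complementary $(\ell-e)$-minor of $\phi$. So the two ideals agree and $h(P)=0$.

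The exact sequence in Proposition \ref{LocalProp} now gives $h(M)=h(W)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LocalProp} i)]
We are in case a) of Theorem \ref{Classification}. Since $w$ has degree $0$, the complex above is two-periodic as a complex of graded modules. So for graded $P$ the refinement
\[
h_q(P)=\sum_{j\in\ZZ/m}\big(\dim\TExt^0(M,P)_j-\dim\TExt^1(M,P)_j\big)q^j\ \in\ \ZZ[q]/(q^m-1)
\]
is also additive, and $h_q(P(-j))=q^jh_q(P)$.

Setting $x=y=z=0$ turns $\phi$ into a graded map of free $\CC[[t]]$-modules with non-zero determinant. As $t$ has degree $0$, the source and target of $\phi$ therefore have the same number of generators in each degree. Hence $h_q(\CC)=0$, and $h_q$ vanishes on graded modules of finite length. The elements $x,y,z$ are a system of parameters, so they form an $M$-regular sequence, and
\[
(1-q^{\deg x})(1-q^{\deg y})(1-q^{\deg z})\,h_q(M)=h_q\big(M/(x,y,z)M\big)=0.
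\]
The three degrees are prime to $m$, so $h_q(M)$ vanishes at every $m$-th root of unity other than $1$. It vanishes at $1$ by Lemma \ref{Herbrand}. Thus $h_q(M)=0$.

The constant term gives $\dim\TExt^0(M,M)_0=\dim\Ext^1(M,M)_0=0$. So the identity of $M$ factors through a free module, and $M$ is free.
\end{proof}

Part ii) is proved in Appendix \ref{App}.

\subsection{Determinantal Presentations}
We return to the line bundle $L$ and the sequences \eqref{Sequences}.

\begin{prop}\label{Resolution}\hfil
\begin{itemize}
\item[i)] If $X$ has no point of type $cAx/4$, there is an exact sequence
\[
0\to F_1\xrightarrow{\ \alpha\ }F_0\to N\to0\qquad\text{with }F_0,F_1\in\add T.
\]
\item[ii)] In general there is an extension $0\to N\otimes\omega^{-1}\to N'\to N\to0$ and an exact sequence
\[
0\to F_1'\xrightarrow{\ \alpha'\ }F_0'\to N'\to0\qquad\text{with }F_0',F_1'\in\add T.
\]
\end{itemize}
\end{prop}
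\begin{proof}
By Lemma \ref{Rigid} v), $\Omega$ is locally free away from the finitely many singular points $p$ of $\cX$. By Lemma \ref{Basic} i), for any sheaf $F$ the map to completed stalks
\begin{equation}\label{LocalGlobal}
\Ext^1(\Omega,F)\to\bigoplus_p\Ext^1_{S}(\Omega_p,F_p)_0
\end{equation}
is therefore surjective. Taking $F=\Omega$ and using Lemma \ref{Rigid} i) and iv), we see that each $\Omega_p$ satisfies the hypotheses of Proposition \ref{LocalProp}.

If there is no point of type $cAx/4$, then $\Omega$ is a vector bundle. It lies in $\cG$ and $\Ext^1(\Omega,T)=0$, so $\Omega\in\add T$ by Proposition \ref{Tilting} ii). This proves i).

In general, Proposition \ref{LocalProp} and the surjectivity of \eqref{LocalGlobal} for $F=\Omega\otimes\omega^{-1}$ give an extension
\[
0\to\Omega\otimes\omega^{-1}\to\Omega'\to\Omega\to0
\]
with $\Omega'$ a vector bundle. The inclusion $\Omega\otimes\omega^{-1}\to T^{\oplus a}\otimes\omega^{-1}$ extends to $\Omega'$ by Lemma \ref{Rigid} iv). Together with $\Omega'\to\Omega\to T^{\oplus a}$ this gives a map
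\[
\Omega'\to(T^{\oplus a}\otimes\omega^{-1})\oplus T^{\oplus a}.
\]
By the snake lemma it is injective, and its cokernel $N'$ is an extension of $N$ by $N\otimes\omega^{-1}$. So $N'$ lies in $\cG$ and locally has projective dimension at most one. Also $\Ext^2(N',T)=0$, by Lemma \ref{Rigid} iii) for $E=T$ and $E=T\otimes\omega$.

Let $F_1'$ be the kernel of an approximation $F_0'\to N'$. It is a vector bundle in $\cG$, and $\Ext^1(F_1',T)\cong\Ext^2(N',T)=0$. Hence $F_1'\in\add T$.
\end{proof}

Over $U$ we have $N=L$, and the sequences above are sequences of vector bundles. They give isomorphisms
\[
\det F_0\otimes(\det F_1)^{-1}\cong L,\qquad
\det F_0'\otimes\det(F_1'\oplus\omega^{-1})^{-1}\cong L^2
\]
over $U$, and hence on $\cX$.

\begin{cor}\label{Determinants}\hfil
\begin{itemize}
\item[i)] If $X$ has no point of type $cAx/4$, every $s\in H^0(L)$ is the determinant of a map $(\alpha,\beta):F_1\oplus\cO\to F_0$.
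\item[ii)] In general, for all $s,s'\in H^0(L)$ the product $ss'$ is the determinant of a map $F_1'\oplus\omega^{-1}\oplus\cO\to F_0'$.
\end{itemize}
\end{cor}
\begin{proof}
For i), $s$ is a section of $N$, and it lifts to a section $\beta$ of $F_0$ since $H^1(F_1)=0$. The identity $\det(\alpha,\beta)=s$ holds over $U$, hence everywhere.

For ii), $s'$ defines a map $\omega^{-1}\to N\otimes\omega^{-1}\subset N'$, and $s$ lifts to a section of $N'$ by \eqref{Gprops}. Over $U$ the resulting map $\omega^{-1}\oplus\cO\to N'$ is triangular, with diagonal entries $s'$ and $s$. It lifts to a map $\beta'$ into $F_0'$ because $\omega^{-1}\oplus\cO\in\add T$. Then $\det(\alpha',\beta')=ss'$.
\end{proof}

\section{Results}\label{Results}
We keep Assumption \ref{Setting}, and write $R(L)=\bigoplus_{k\ge0}H^0(L^k)$ for a line bundle $L$ on $\cX$.

\begin{thm}\label{FG}
The $R$-algebra $R(L)$ is finitely generated. In the complete case it is finite over a quotient of a finitely generated ring of semi-invariants of $A$.
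\end{thm}
\begin{proof}
Consider first the complete case. The set
\[
\Gamma=\{(\theta,k)\in\ZZ^{n+1}\times\ZZ: D_\theta\cong L^k\}
\]
is a group of characters of $G\times\mathbb{G}_m$. The intersection $G'$ of their kernels is a reductive group. Let $\mathbb{G}_m$ act on a variable $u$ with weight one. Then
\[
B[u]^{G'}=\bigoplus_{(\theta,k)\in\Gamma,\ k\ge0}\SI_\theta\,u^k.
\]
This ring is a quotient of $R\otimes\CC[\Rep_d(Q)][u]^{G'}$, so it is a finitely generated $R$-algebra by Hilbert's theorem.

Choose isomorphisms $D_\theta\cong L^k$ for a basis of $\Gamma$ and extend them multiplicatively. Then $\rho$ defines a homomorphism of graded $R$-algebras $B[u]^{G'}\to R(L)$. Let $R'$ be its image. Two isomorphisms between the same line bundles differ by a unit of $R$. So Corollary \ref{Determinants} ii), applied to $L^k$, shows that $s^2\in R'$ for every $k$ and every $s\in H^0(L^k)$.

Thus the domain $R(L)$ is integral over $R'$. Its fraction field is generated by one element over that of $R$, so it is finite over the fraction field of $R'$. Being finitely generated over a complete local ring, $R'$ is a Nagata ring. Hence $R(L)$ is a finite $R'$-module.

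In the algebraic case, for $k\ge2$ the cokernel of
\[
\bigoplus_{0<i<k}H^0(L^i)\otimes_RH^0(L^{k-i})\to H^0(L^k)
\]
is supported on the finite complement of $U$, and its formation commutes with completion. It vanishes for $k\gg0$ at points with one-dimensional fibre, by the complete case. The same holds at the other points, since near them a power of $L$ is trivial. So $R(L)$ is finitely generated.
\end{proof}

Put $X_L=\Proj R(L)$. By \cite[Lemma 6.2]{KM}, whose proof also applies in the complete case, $X_L$ is normal, the morphism $X_L\to\Spec R$ contracts no divisor, and the strict transform of $L$ is $\mathbb{Q}$-Cartier and ample. Replacing $L$ by a power does not change $X_L$, and allows us to assume that $R(L)$ is generated in degree one.

\begin{thm}\label{Component}
Suppose that $R(L)$ is generated in degree one. Take $F_0',F_1'$ as in Proposition \ref{Resolution} ii), and arrange as in Section \ref{GIT} that they and $\omega^{-1}$ are standard. Put
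\[
\theta=[F_1']+[\omega^{-1}]+[\cO]-[F_0'].
\]
Then $X_L$ is isomorphic over $\Spec R$ to the main component of $\cM_\theta$.
\end{thm}
\begin{proof}
We have $\sum\theta_id_i=0$ and $D_\theta\cong L^2$. The products $ss'$ span $H^0(L^2)$, so $\rho:\SI_\theta\to H^0(L^2)$ is surjective by Corollary \ref{Determinants} ii). As $R(L^2)$ is generated in degree one, $\bigoplus_k\SI_{k\theta}\to R(L^2)$ is surjective. This gives a closed immersion $X_L\to\cM_\theta$ over $\Spec R$. Its image is integral and contains $U$ as a dense open subset.
\end{proof}

To exclude other components we must control the semi-invariants on the whole representation scheme. This takes two lemmas.

\begin{lem}\label{WeightZero}
In the complete case, $\sigma_a=\det a\in R$ for every endomorphism $a$ of a standard bundle. Hence $\cM_0=\Spec R$.
\end{lem}
\begin{proof}
As $B$ is reduced, it suffices to compare the two functions on each representation $M$ over a field $k$. They agree on the fibres of $T^\vee$. If $\Spec k$ maps into $U$, then $M$ is isomorphic to such a fibre.

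Otherwise $\mathfrak{m}$ acts by zero. The $E_i$ are indecomposable and pairwise non-isomorphic, so $A/\operatorname{rad}A=\CC^{n+1}$. Thus the composition factors of $M$ are the vertex simples with multiplicities $d_i$, just as for the fibre of $T^\vee$ at a $k$-point of $C$. The value $\det M(a)$ depends only on the composition factors, which proves the first claim. The second follows from Theorem \ref{FFT}.
\end{proof}

\begin{lem}\label{Orbit}
In the complete case, let $\alpha:F_1\to F_0$ be a resolution of $N$ as in Proposition \ref{Resolution} i), and let $\gamma:F_1\to F_0$ be any map. Then for all but finitely many $\lambda\in\CC$ there are automorphisms $a$ of $F_1$ and $b$ of $F_0$ with $\alpha+\lambda\gamma=b\alpha a$.
\end{lem}
\begin{proof}
Write $V=\Hom(F_1,F_0)$. We claim that the map
\[
\delta:\End(F_1)\oplus\End(F_0)\to V,\qquad(a,b)\mapsto\alpha a+b\alpha,
\]
is surjective. Given $v\in V$, the composite $F_1\to F_0\to N$ extends along $\alpha$ to a map $F_0\to N$, because $\Ext^1(N,N)=0$. This lifts to some $b\in\End(F_0)$, because $\Ext^1(F_0,F_1)=0$. Then $v-b\alpha$ factors through $\alpha$, as claimed.

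The unit groups of the finite dimensional algebras $\End(F_i)\otimes_RR/\mathfrak{m}$ act on $V/\mathfrak{m}V$, and by the claim the orbit of $\alpha$ is open. So it contains $\alpha+\lambda\gamma$ for all but finitely many $\lambda$. Units lift to $\End(F_i)$, so it remains to show that any $v\in\alpha+\mathfrak{m}V$ has the form $b\alpha a$.

If $v\in\alpha+\mathfrak{m}^kV$ with $k\ge1$, write $v-\alpha=\delta(a,b)$ with $a$ and $b$ divisible by $\mathfrak{m}^k$. Then $(1-b)v(1-a)\in\alpha+\mathfrak{m}^{2k}V$. Iterating, the products of these automorphisms converge since $R$ is complete.
\end{proof}

Now suppose that we are in the complete case and that $X$ has no point of type $cAx/4$. Applying $\Hom(T,-)$ to Proposition \ref{Resolution} i) gives a projective resolution of the $A$-module $\Hom(T,L)$ of length one. This module therefore has a class in the Grothendieck group $\ZZ^{n+1}$ of projective $A$-modules, and we define
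\[
\theta_L:=[\cO]-[\Hom(T,L)]=[F_1]+[\cO]-[F_0].
\]
This is a stability condition, independent of the resolution, and $D_{\theta_L}\cong L$.

\begin{thm}\label{Whole}
Suppose that we are in the complete case and that $X$ has no point of type $cAx/4$.
\begin{itemize}
\item[i)] For every line bundle $L$ the map $\rho:\SI_{\theta_L}\to H^0(L)$ is an isomorphism.
\item[ii)] If $L$ and $L'$ have sections with no common zero on $U$, then $\theta_{L\otimes L'}=\theta_L+\theta_{L'}$.
\item[iii)] If $R(L)$ is generated in degree one, then $\bigoplus_{k\ge0}\SI_{k\theta_L}\cong R(L)$, and so $\cM_{\theta_L}\cong X_L$.
\end{itemize}
\end{thm}
\begin{proof}
i) Since $d_0=1$, the semi-invariant $\sigma_{(\alpha,\beta)}$ is $R$-linear in $\beta\in H^0(F_0)$. It vanishes if $\beta$ factors through $\alpha$. So it depends only on the image $s\in H^0(L)$ of $\beta$, and we denote it by $\sigma_s$. By Corollary \ref{Determinants} i), $s\mapsto\sigma_s$ is an $R$-linear section of $\rho$. Let $\Sigma$ be its image. By Theorem \ref{FFT} it suffices to show that $\sigma_\varphi\in\Sigma$ for each $\varphi:G_1\to G_0$ with $[G_1]-[G_0]=\theta_L$.

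The standard bundles $G_1\oplus F_0$ and $F_1\oplus G_0\oplus\cO$ have the same summands. Replace $\varphi$ by $\varphi\oplus\mathrm{id}_{F_0}$ and $\alpha$ by $\alpha\oplus\mathrm{id}_{G_0}$, and reorder the summands. This changes $\sigma_\varphi$ at most by a sign and leaves $\Sigma$ unchanged. So we may assume that
\[
\varphi=(\alpha+\gamma,\beta):F_1\oplus\cO\to F_0.
\]
For all but finitely many $\lambda$, Lemma \ref{Orbit} gives $\alpha+\lambda\gamma=b\alpha a$, and then Lemma \ref{WeightZero} gives
\[
\sigma_{(\alpha+\lambda\gamma,\beta)}=\det(a)\det(b)\,\sigma_{(\alpha,\,b^{-1}\beta)}\in\Sigma.
\]
The left side is a polynomial in $\lambda$ with coefficients in $\SI_{\theta_L}$, and $\Sigma$ is a vector subspace. So it lies in $\Sigma$ for all $\lambda$, and in particular for $\lambda=1$.

ii) We first show that $H^1(U,T^\vee)=0$. This group lies between $H^1(T^\vee)=\Ext^1(T,\cO)=0$ and
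\[
H^2_C(T^\vee)=\varinjlim_k\Ext^2(\cO/\mathfrak{m}^k\cO,T^\vee).
\]
By Lemma \ref{Basic} iii) each term of the limit is dual to $H^1((T/\mathfrak{m}^kT)\otimes\omega)$, which vanishes by \eqref{Gprops}.

The two sections give an exact Koszul complex $0\to\cO\to L\oplus L'\to L\otimes L'\to0$ on $U$. Tensoring with $T^\vee$ and taking sections over $U$, we obtain an exact sequence of $A$-modules
\[
0\to\Hom(T,\cO)\to\Hom(T,L)\oplus\Hom(T,L')\to\Hom(T,L\otimes L')\to0.
\]
Taking classes proves ii).

iii) The closed fibre of $X_L$ has dimension at most one, so two general sections $s,s'\in H^0(L)$ of $\cO_{X_L}(1)$ have no common zero on it. As $X_L$ is proper over a local ring, they have no common zero on $X_L$, and hence none on $U$. Applying ii) to $s^k$ and $s'$ gives $\theta_{L^{k+1}}=\theta_{L^k}+\theta_L$ for all $k\ge0$. So $\theta_{L^k}=k\theta_L$, and by i) the homomorphism $\rho:\bigoplus_k\SI_{k\theta_L}\to R(L)$ is bijective in each degree.
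\end{proof}

\begin{rem}
In the situation of iii), the $\sigma_s$ generate the ring $\bigoplus_k\SI_{k\theta_L}$. So a module of dimension $d$, corresponding to a complex $E$ on $\cX$, is $\theta_L$-semistable if and only if $\mathbb{R}\Hom(N/s\cO,E)=0$ for some non-zero $s\in H^0(L)$.
\end{rem}

\section{Applications}\label{Applications}

\subsection{Flips}
We call $f$ a \emph{flipping contraction} if it is not an isomorphism and $-K_X$ is $f$-ample. We do not require $X$ to be $\mathbb{Q}$-factorial or the exceptional curve to be irreducible. The \emph{flip} is a normal $X^+$ with a small projective morphism to $\Spec R$ for which $K_{X^+}$ is $\mathbb{Q}$-Cartier and ample.

\begin{cor}\label{Flips}
Let $f:X\to\Spec R$ be a flipping contraction of a terminal threefold.
\begin{itemize}
\item[i)] The flip $X^+$ exists.
\item[ii)] There are a tilting bundle $T=\bigoplus E_i$ on $\cX$ and stability conditions $\theta^\pm$ such that $X$, $\Spec R$ and $X^+$ are the main components of $\cM_{\theta^-}$, $\cM_0$ and $\cM_{\theta^+}$.
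\item[iii)] In the complete case, if $X$ has no point of type $cAx/4$, then
\[
X\cong\cM_{\theta^-},\qquad\Spec R\cong\cM_0,\qquad X^+\cong\cM_{\theta^+},
\]
where $\theta^\pm=\theta_{\omega^{\pm k}}$ for any sufficiently divisible $k>0$.
\end{itemize}
\end{cor}
\begin{proof}
By Theorem \ref{FG} the algebra $R(\omega)$ is finitely generated, and $X_\omega$ is the flip. Also $X_{\omega^{-1}}=X$. For sufficiently divisible $k$ both algebras $R(\omega^{\pm k})$ are generated in degree one. Part ii) is then Theorem \ref{Component} for $\omega^{-k}$ and $\omega^k$, with all the bundles involved made standard, together with the surjection $\rho:\SI_0\to R$. Part iii) is Theorem \ref{Whole} iii) and Lemma \ref{WeightZero}.
\end{proof}

Existence of flips is local on the base, so part i) recovers the flip theorem of \cite{Mo88} for algebraic threefolds.

\subsection{Flops and Other Small Modifications}
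Since we only assumed $-K_X$ to be nef, the exceptional locus may contain both flipping and flopping curves. One algebra then produces every model obtained by modifying them.

\begin{cor}\label{All}
In the complete case, suppose that $X$ is $\mathbb{Q}$-factorial. Then every normal $X'$ with a small projective birational morphism to $\Spec R$ is the main component of a quiver GIT quotient of $A$ with dimension vector $d$. If $X$ has no point of type $cAx/4$, then $X'$ is the entire quotient for a suitable stability condition.
\end{cor}
\begin{proof}
A multiple of the strict transform of an ample divisor on $X'$ defines a line bundle $L$ on $\cX$ with $X_L=X'$ and $R(L)$ generated in degree one. Apply Theorems \ref{Component} and \ref{Whole}.
\end{proof}

For Gorenstein flops the relation between such models and quiver GIT is described in \cite{We}, and a moduli construction of non-Gorenstein terminal flops is given in \cite{AC}.

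\subsection{Example: A Toric Flip}\label{Example}
Let $\mathbb{G}_m$ act on $\CC[x_1,x_2,y_1,y_2]$ with weights $(5,1,-2,-3)$, and let $R$ be the completed ring of invariants. The quotient stack of the locus $(x_1,x_2)\ne0$ is the canonical covering stack of a flipping contraction, with one singular point $\frac15(1,2,3)$, and $\omega=\cO(-1)$. The flip $X^+$ is the quotient of the locus $(y_1,y_2)\neq0$ and has points of index $2$ and $3$.

Here $H^1(\cO(j))=0$ exactly when $j\ge-5$, and $T=\cO\oplus\cO(1)\oplus\dots\oplus\cO(5)$. Take $L=\omega^6$, for which $R(L)$ is generated in degree one. Then $N=(y_1^3,y_1^2y_2,y_2^2)L$ has the resolution
\[
0\to\cO(3)\oplus\cO(4)\to\cO\oplus\cO(1)\oplus\cO\to N\to0,
\]
and Corollary \ref{Determinants} i) is the identity
\[
\det\begin{pmatrix}y_2&0&a\\-y_1&y_2&b\\0&-y_1^2&c\end{pmatrix}=ay_1^3+by_1^2y_2+cy_2^2,
\qquad a,c\in R,\quad b\in H^0(\cO(1)).
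\]
Applying Theorem \ref{Whole} to $\cO(5)$ and to $L$ gives
\[
X\cong\cM_{(1,0,0,0,0,-1)},\qquad X^+\cong\cM_{(-1,-1,0,1,1,0)}.
\]

The line bundle $\cO(j)|_U$ extends to a line bundle on $X^+$ only if $6$ divides $j$. This has two consequences. Firstly, $X^+$ is not the main component of $\cM_\theta$ for any generic $\theta$, since the tautological bundle would then provide an extension of $\cO(1)|_U$.

Secondly, the stack is needed. Van den Bergh's tilting bundle on the variety $X$ is $\cO\oplus\cO(5)$. For its endomorphism algebra and dimension vector $(1,1)$, the semi-invariants are spanned by products of paths. So the main components of the quotients are $\Spec R$ and the blow-ups of the modules $H^0(\cO(\pm5))$. On these blow-ups $\cO(\pm5)|_U$ extends to a line bundle, so neither is $X^+$.

\appendix
\section{Points of Type \texorpdfstring{$cAx/4$}{cAx/4}}\label{App}
We prove Proposition \ref{LocalProp} ii), with $S$ as in Theorem \ref{Classification} b). The generator $\operatorname{Res}(dx\,dy\,dz\,dt/w)$ of $\omega_S$ has degree $1$, so $\omega_S^{-1}\cong S(1)$.

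The argument restricts to the surface $\bar S=S/(z)$. The series $g(0,t)$ is non-zero and odd in $t$. After a graded change of the coordinate $t$ we therefore have
\[
\bar S=\CC[[x,y,t]]/(x^2+y^2+t^\nu)\qquad\text{with $\nu$ odd.}
\]
We write $\syz$ for the first syzygy, and $\simeq$ for graded isomorphism up to free summands.

\begin{applem}\label{Surface}
Every graded maximal Cohen--Macaulay $\bar S$-module $P$ satisfies $\syz P\simeq P(-1)$ and $P(2)\simeq P$.
\end{applem}
\begin{proof}
For $0<a<\nu$ consider the matrices
\[
c=\begin{pmatrix}x&y\\y&-x\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\phi_a=\begin{pmatrix}c&t^aI\\t^{\nu-a}I&-c\end{pmatrix}.
\]
Then $\phi_a^2=(x^2+y^2+t^\nu)I$. Let $F$ be the free $\bar S$-module with generators of degrees $0,2,2a-1,2a+1$. As $\nu$ is odd, $\phi_a$ is a graded map $F(-1)\to F$. Its cokernel $P_a$ therefore satisfies $\syz P_a\cong P_a(-1)$. The invertible matrix $\operatorname{diag}(J,-J)$ has degree $2$ and anticommutes with $\phi_a$, so also $P_a(2)\cong P_a$. It remains to show that every non-free indecomposable graded maximal Cohen--Macaulay module is some $P_a(j)$.

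Using the basis $(1,\pm i)$ of $\CC^2$ one finds that, without the grading,
\[
P_a\cong(x+iy,t^a)\oplus(x-iy,t^a),\qquad\text{and}\qquad(x-iy,t^a)\cong(x+iy,t^{\nu-a}).
\]
The ideals $(x+iy,t^a)$ for $0<a<\nu$ are the distinct non-free indecomposable maximal Cohen--Macaulay modules over the $A_{\nu-1}$ singularity $\bar S$, see \cite{Yo}. The two summands of $P_a$ are exchanged by a generator of $\mu_4$, and they are not isomorphic as $\nu$ is odd. So $P_a$ is indecomposable as a graded module.

Any graded $P$ is a summand of $\bigoplus_{j\in\ZZ/4}P(j)$, and this sum is induced from the ungraded module underlying $P$. Hence $P$ is a summand of a sum of modules $P_a(j)$ and $\bar S(j)$. The claim follows from the Krull--Schmidt theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LocalProp} ii)]
For $j\in\ZZ/4$ put
\[
V_j=\TExt^0_S(M,M)_j,\qquad W_j=\Ext^1_S(M,M)_j,
\]
and define $\bar V_j$ and $\bar W_j$ in the same way for the $\bar S$-module $\bar M=M/zM$.

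By hypothesis $W_0=0$. Let $Y$ be the punctured spectrum of $S$, on which $M$ is a vector bundle. As $M$ has depth $3$, we have $\Ext^1_S(M,M)=H^1(Y,\mathcal{E}nd\,M)$. By local duality this is dual, compatibly with the grading, to $H^1(Y,\mathcal{E}nd\,M\otimes\omega_S)$. Since $\omega_S\cong S(-1)$, it follows that $W_3\cong W_0^*=0$.

The sequence $0\to M(-1)\xrightarrow{z}M\to\bar M\to0$ gives exact sequences
\[
V_j\to\bar V_j\to W_{j-1}\to W_j\to\bar W_j.
\]
As $W_0=W_3=0$, the maps
\[
V_0\to\bar V_0,\qquad V_1\to\bar V_1,\qquad\bar V_3\to W_2
\]
are surjective and $W_1\to\bar W_1$ is injective. By Lemma \ref{Surface} we have $\bar V_1\cong\bar V_3$ and
\[
\bar W_1\cong\TExt^0_{\bar S}(\syz\bar M,\bar M(1))_0\cong\bar V_2\cong\bar V_0.
\]
Therefore
\[
\sum_j\dim V_j\ \ge\ \dim\bar V_0+\dim\bar V_1\ =\ \dim\bar W_1+\dim\bar V_3\ \ge\ \dim W_1+\dim W_2\ =\ \sum_j\dim W_j.
\]
The two ends are equal by Lemma \ref{Herbrand}. Hence $W_1\to\bar W_1$ is bijective.

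By Lemma \ref{Surface} again, $\syz\bar M\simeq\bar M(1)$. The corresponding class in $\bar W_1$ is an extension of $\bar M$ by $\bar M(1)$ with free middle term. Lift this class to $W_1$. We obtain a graded extension $0\to M(1)\to M'\to M\to0$ such that $M'/zM'$ is free over $\bar S$. Since $z$ is a non-zerodivisor on $M'$, the module $M'$ is free.
\end{proof}

\end{document}
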